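\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Re{\mathop{\rm Re}\nolimits}
\def\dist{\mathop{\rm dist}\nolimits}
\def\m{\mathfrak m}
\def\cE{\mathcal E}
\def\cV{\mathcal V}
\def\cU{\mathcal U}
\def\cC{\mathcal C}
\def\cZ{\mathcal Z}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\title[Blow-up for semilinear $p$-evolution equations]
{Blow-up for semilinear $p$-evolution equations in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all solutions with negative energy of the focusing equation
$D_tu+|D_x|^pu=|u|^{2\sigma}u$ on the line blow up in finite time, for every
order $p>1$ and every $\sigma$ above an explicit exponent $\sigma_p<2p$. For
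the biharmonic equation $\sigma_4=9/2$, which covers all smooth
supercritical powers. No symmetry and no weighted condition is imposed on
the data. If the energy is sufficiently negative, the result extends to
variable lower order coefficients and to the circle.
\end{abstract}

\maketitle

\section{Introduction and main result}

Let $p>1$ and $\sigma>p$ be real numbers. The subject of this paper is the
Cauchy problem
\begin{equation}\label{CP}
\begin{cases}
P(u)(t,x)=0,&(t,x)\in[0,T]\times\R\\
u(0,x)=u_0(x),&x\in\R
\end{cases}
\end{equation}
for the focusing semilinear $p$-evolution operator
\begin{equation}\label{op}
P(u):=D_tu+Lu-|u|^{2\sigma}u,\qquad L:=|D_x|^p+L_1,\qquad
L_1:=\sum_{0\le j\le p-1}a_j(x)D_x^j .
\end{equation}
Here $D=-i\partial$, the $a_j$ belong to the space $\mathcal B^\infty(\R)$ of
smooth complex functions with bounded derivatives of every order $\geq0$,
and $L_1$ is symmetric. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$
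for the scalar product and the norm of $L^2$.

Since $L$ is symmetric, the mass $\|u\|^2$ and the energy
\[
\cE(u):=\langle Lu,u\rangle-\frac1{\sigma+1}\int|u|^{2\sigma+2}dx
\]
are conserved. The condition $\sigma>p$ says that the equation is mass
supercritical. For $\sigma<p$ the two conservation laws would bound the
$H^{p/2}$ norm, by the Gagliardo--Nirenberg inequality.

For $p=2$ we have the nonlinear Schr\"odinger equation. For $p=4$ the class
\eqref{op} contains the biharmonic equation
\[
i\partial_tu=\partial_x^4u-a\,\partial_x^2u-|u|^{2\sigma}u,\qquad a\in\R,
\]
which models the effect of fourth order dispersion on self-focusing
(cf.\ \cite{KS,FIP}). For $1<p<2$ it contains the fractional Schr\"odinger
equation.

When $p$ is even, \eqref{op} is a differential operator of the type studied
by Ascanelli and Boiti \cite{AB}. Building on the linear theory of
\cite{ABZ}, they solved semilinear $p$-evolution equations in $H^\infty$ on a
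small time interval, under decay conditions on the lower order coefficients
(see also \cite{AAC}). For \eqref{op} the local theory is elementary: each
$u_0\in H^{p/2}$ generates a maximal solution $u\in C([0,T^*);H^{p/2})$, see
Lemma~\ref{local}. We ask whether $T^*$ can be finite, and for which data.

For second order equations the classical answer is the following.

\begin{Th}[Glassey \cite{G}]
Let $p=2$, $L_1=0$ and $\sigma\ge2$. If $u_0\in H^1$, $xu_0\in L^2$ and
$\cE(u_0)<0$, then $T^*<\infty$.
\end{Th}

The weighted condition was removed for $\sigma=2$ by Ogawa and Tsutsumi
\cite{OT}. For recent progress on supercritical equations of second order
see \cite{Y,Pre}. Glassey's proof uses the fact that the mass current is a
multiple of the momentum density, and this is false for every $p\ne2$.

For $p=4$ singular solutions were observed numerically in \cite{FIP,BF}.
Boulenger and Lenzmann \cite{BL} proved blow-up for \emph{radial} solutions
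in dimension $n\ge2$, and Boulenger, Himmelsbach and Lenzmann \cite{BHL} did
so for $1<p<2$. Radial symmetry keeps the concentration near the origin, and
no such mechanism exists on the line. The one-dimensional results that we
know of are perturbative and concern the critical power $\sigma=p$, with
$p=1$ in \cite{KLR} and $p$ close to $2$ in \cite{La}. For $p\neq2$ and the
powers considered below, we know of no published proof that even one
solution on the line blows up.

To state our result, set
\begin{equation}\label{taup}
\tau_p:=\max_{\xi\ge0}\frac{|\xi^{p-1}-\xi|}{1+\xi^p},\qquad
\sigma_p:=p\,(1+\tau_p^2).
\end{equation}

\begin{Th}\label{main}
Let $p>1$ and $\sigma>\sigma_p$.
\begin{itemize}
\item[(i)] For every $\m>0$ there are $\cE_0,C_0>0$ such that, if
$u_0\in H^{p/2}(\R)$, $\|u_0\|^2\le\m$ and $\cE(u_0)<-\cE_0$, then
\begin{equation}\label{life}
T^*\le C_0\,|\cE(u_0)|^{-1+1/p}.
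\end{equation}
\item[(ii)] If $L_1=0$, then $T^*<\infty$ for every $u_0\in H^{p/2}(\R)$ with
$\cE(u_0)<0$.
\end{itemize}
In both cases $\|u(t)\|_{H^{p/2}}$ and $\|u(t)\|_{L^\infty}$ tend to infinity
as $t\to T^*$.
\end{Th}

\begin{Rem}\label{values}
For $p=4$ and $p=6$ the quotient in \eqref{taup} equals $|y|/(y^2+2)$ and
$|y|/(y^2+1)$ respectively, where $y=\xi-1/\xi$. Hence
\[
\sigma_2=2,\qquad\sigma_4=\frac92,\qquad\sigma_6=\frac{15}2 .
\]
In general the substitution $\xi=e^{2s/p}$ turns it into
$|\sinh((1-2/p)s)|/\cosh s$, so that $\tau_p\le|1-2/p|$. Thus $\sigma_p<2p$
for all $p$, and $\sigma_p<2$ for $1<p<2$. In particular, for $1<p<2$ and for
$p=4$ the theorem covers every integer $\sigma>p$, that is, every smooth
supercritical power.
\end{Rem}

If $v\in H^\infty\setminus\{0\}$, the data $\nu^{1/2}v(\nu x)$ have fixed mass
and their energy tends to $-\infty$ as $\nu\to\infty$. So, for every even $p$,
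the existence theorem of \cite{AB} cannot be made global, even for
conservative equations with constant coefficients and data of small mass. We
claim no novelty for $p=2$. For $p\ne2$ we do not reach the powers
$p\le\sigma\le\sigma_p$; see Remark~\ref{gap}.

The proof uses a virial functional $\int\phi\,\Re(\bar uD_xu)\,dx$ with a
bounded weight $\phi$ which depends on $u$ and has slope close to $1$ wherever
$u$ concentrates. The weight travels with the mass. Its motion contributes
the product of a mean velocity and a momentum, which we bound by $p\tau_p^2$
times the kinetic energy. For $p\neq2$ the weight must also be smooth, though
$u$ may concentrate at arbitrarily small scales. We therefore build one weight
for each of a sequence of scales, use it only where the coarser ones fall
short, and let it act only on frequencies much higher than its own.

Weights built from the mass distribution go back to the interaction Morawetz
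inequalities \cite{CKSTT,PV}. A slope-constrained projection is among the
tools of Yang \cite{Y} for the cubic equation in $\R^3$, and this suggested
the one used here, which is the classical isotonic regression \cite{BBBB}.
The separation of frequencies is in the spirit of Bony's paraproduct
\cite{Bo}.

Section~\ref{secvir} contains the virial estimate, from which
Theorem~\ref{main} is deduced in Section~\ref{secsemi}. In
Section~\ref{secgen} we treat the circle and, for a range of powers,
non-radial solutions in $\R^n$. Appendices~\ref{appA} and~\ref{appB} contain
the properties of the projection and the pseudo-differential estimates.

\section{The virial estimate}\label{secvir}

In this section $u\in C([0,T];H^p)\cap C^1([0,T];L^2)$ is a solution of
\eqref{CP} with $\|u_0\|^2\le\m$, and $\sigma$ may be any positive number. We
write $D=D_x$ and
\[
\rho:=|u|^2,\quad Y:=\int_{-\infty}^x\rho\,dy,\quad F:=|D|^{p/2}u,\quad
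K:=\int|F|^2dx,\quad U:=\int|u|^{2\sigma+2}dx .
\]
Our goal is the following estimate.

\begin{Th}\label{virial}
For every $\epsilon>0$ there is a constant $C_1$, depending only on
$\epsilon,\m,p,\sigma,L_1$, and there is a Lipschitz function
$\cV:[0,T]\to\R$ such that, almost everywhere in $[0,T]$,
\begin{equation}\label{vir}
|\cV|^p\le C_1K,\qquad
\cV'\le\sigma_pK-\frac{\sigma}{\sigma+1}U+\epsilon(K+U)+C_1 .
\end{equation}
\end{Th}

We begin with the scales. Let $k_0\ge5$ be a large integer, to be chosen in
terms of $\epsilon,\m,p,\sigma,L_1$. Set $\beta:=16(\sigma+1)$ and
\[
\lambda_k:=e^{k^3},\quad N_k:=e^{k^2},\quad
\varepsilon_k:=\frac{\lambda_{k-1}}{\lambda_k}\le e^{-k^2},\qquad
\ell_{k_0}:=1,\quad\ell_k:=\lambda_k^{-\beta}\ \ (k>k_0).
\]
Then
\begin{equation}\label{ratio}
\ell_k/\ell_j\le\lambda_j/\lambda_k\qquad(k_0\le j\le k).
\end{equation}
We require $\lambda_{k_0}\ge\m$, and we fix $k_1>2k_0$ such that
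$\rho\le\lambda_{k_1}$ on $[0,T]\times\R$. The letter $C$ and the symbol
$O(\cdot)$ refer to constants depending only on $p,\sigma,L_1$. In particular
they do not depend on $k,k_0,k_1,T$ or $u$.

Take a real even $\gamma\in C_0^\infty(-1,1)$ with $\|\gamma\|=1$, and put
\[
G:=\gamma^2,\qquad\Gamma(x):=\int_{-\infty}^xG\,dy,\qquad
\omega(x):=\langle x\rangle^{-(1+p)/2},\qquad\langle x\rangle:=\sqrt{1+x^2}.
\]
The weight $\omega$ is integrable because $p>1$. Let
$G_k:=\ell_k^{-1}G(\cdot/\ell_k)$ and
$\omega_k:=\ell_k^{-1}\omega(\cdot/\ell_k)$. We shall use that
$\omega_k*\omega_j\le C\omega_j$ for $j\le k$, and that for $f\ge0$ the
function $\omega_k*f$ varies by a bounded factor on intervals of length
$4\ell_k$.

Take also smooth $\theta,\eta:\R\to[0,1]$, with $\theta$ even, equal to $1$ on
$[-1,1]$ and supported in $(-2,2)$, and with $\eta=0$ on $(-\infty,1]$ and
$\eta=1$ on $[2,\infty)$. The multiplier
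\[
m_k(\xi):=\eta\big(k^{-2}\log|\ell_k\xi|\big)
\]
vanishes for $|\ell_k\xi|\le N_k$ and equals $1$ for $|\ell_k\xi|\ge N_k^2$.
With $w_k:=m_k(D)u$ and $\Gamma_{k,x}:=\Gamma((\cdot-x)/\ell_k)$ we define
\begin{gather*}
\rho_k:=G_k*\rho,\qquad Y_k:=G_k*Y,\qquad e_k:=G_k*|F|^2,\\
M_k:=\omega_k*\rho,\qquad E_k:=\omega_k*|F|^2,\\
J_k(x):=\langle i[L,\Gamma_{k,x}]u,u\rangle,\qquad
q_k:=G_k*\Re(\bar w_kDw_k).
\end{gather*}
Since $Y_k(x)=\langle(1-\Gamma_{k,x})u,u\rangle$, the equation gives
\begin{equation}\label{cont}
\partial_xY_k=\rho_k,\qquad\partial_tY_k=-J_k .
\end{equation}
Thus $J_k$ is the mass current at scale $\ell_k$, while $q_k$ is the momentum
density of the high frequencies. Both are close to moments of the measure
\[
d\mu_k:=(2\pi)^{-1}\big|\widehat{\gamma_{k,x}u}(\xi)\big|^2d\xi,\qquad
\gamma_{k,x}:=\ell_k^{-1/2}\gamma((\cdot-x)/\ell_k),
\]
which depends on $(t,x)$ and has total mass $\rho_k$. The precise statement is
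proved in Appendix~\ref{appB}.

\begin{Lemma}\label{moments}
Let $\delta:=\min\{1,p-1\}$, $k\geq k_0$, $R\ge1/\ell_k$ and
$Q:=M_k+R^{-p}E_k$. At every point,
\begin{align}
\Big|J_k-p\int|\xi|^{p-2}\xi\,d\mu_k\Big|&\le C(\ell_kR)^{-\delta}R^{p-1}Q,
\label{mJ}\\
\Big|q_k-m_k(R)^2\int\xi\,d\mu_k\Big|&\le C\big((\ell_kR)^{-1}+k^{-2}\big)RQ,
\label{mq}\\
\Big|e_k-\int|\xi|^pd\mu_k\Big|&\le C(\ell_kR)^{-\delta}R^pQ,\label{me}\\
|q_k|&\le C(\ell_k/N_k)^{p-1}E_k.\label{high}
\end{align}
Moreover
\begin{equation}\label{rough}
\int\big(1+|\xi/R|^p\big)d\mu_k\le CQ,\qquad|J_k|\le CR^{p-1}Q,\qquad
|q_k|\le CRQ,
\end{equation}
and the last inequality holds for all $R>0$.
\end{Lemma}

We now construct the weights. For $k_0<k\le k_1$ we apply Lemma~\ref{proj} to
$Z=Y_k/\lambda_k$. At each time it yields a closed set $\cC_k$, whose
complement is a union of bounded intervals called $k$-\emph{blocks}, and a
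function $\Phi_k$. Let $\Pi_k$ be the operator which replaces a function by
its mean on each $k$-block and leaves it unchanged on $\cC_k$. Then
$\Phi_k=Y_k/\lambda_k$ on $\cC_k$, $\Phi_k'=1$ on the $k$-blocks, and by
\eqref{cont}
\begin{equation}\label{Phi}
\Phi_k'=\frac{\Pi_k\rho_k}{\lambda_k}\in[0,1],\qquad
\partial_t\Phi_k=-v_k,\qquad v_k:=\frac{\Pi_kJ_k}{\lambda_k}.
\end{equation}
Primes on functions of $(t,x)$ denote $x$-derivatives. Starting from
$\chi_{k_0}:=1$, we put
\begin{gather*}
g_k:=G_k*\Phi_k',\qquad h_k:=\chi_{k-1}g_k,\qquad\chi_k:=\chi_{k-1}(1-g_k),
\qquad\cU_k:=\{x:\chi_{k-1}>0\},\\
\zeta_k:=\Phi_k-\frac{Y_{k-1}}{\lambda_k},\qquad\psi_k:=\chi_{k-1}\zeta_k,
\qquad\phi_k:=G_k*\psi_k .
\end{gather*}
The function $\phi_k$ is the weight at scale $\ell_k$. Its slope will be close
to $h_k$, and $\chi_k$ is the slope still missing after this scale. Clearly
$g_k,h_k,\chi_k$ take values in $[0,1]$ and
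\begin{equation}\label{tele}
\sum_{k_0<k\le k_1}h_k=1-\chi_{k_1},\qquad|\chi_k'|+|h_k'|\le C/\ell_k .
\end{equation}

\begin{Lemma}\label{geom}
If $k_0$ is large, the following hold for $k_0<k\le k_1$.
\begin{itemize}
\item[(i)] If $k_0\le j<k$ and $\dist(x,\cU_k)\le2\ell_j$, then
$M_j(x)\le C\lambda_j$.
\item[(ii)] $\Pi_kM_k\le C\lambda_k$.
\item[(iii)] A $k$-block which meets $\cU_k$ has length at most
$C\varepsilon_k\ell_{k-1}\le\ell_{k-1}$. Moreover
$|\chi_{k-1}-\Pi_k\chi_{k-1}|\le C\varepsilon_k$ on $\R$.
\item[(iv)] On $\cU_k$ we have
$|\zeta_k|\le C\ell_{k-1}M_{k-1}/\lambda_k\le C\varepsilon_k\ell_{k-1}$.
\item[(v)] $|\psi_k|+|\psi_k'-\chi_{k-1}\Phi_k'|+|\phi_k'-h_k|\le
C\varepsilon_k$.
\end{itemize}
\end{Lemma}

\begin{proof}
If $j>k_0$ and $\dist(x,\cC_j)\le3\ell_j$, then Lemma~\ref{proj}(b) gives
\begin{equation}\label{growth}
\int_{|y-x|\le d}\rho\,dy\le4\lambda_j(d+4\ell_j)\le20\lambda_jd
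\qquad\text{for all }d\ge\ell_j .
\end{equation}
For $j=k_0$ the same bound holds at every $x$, because $\m\le\lambda_{k_0}$.
Summing over dyadic values of $d$, we see that \eqref{growth} implies
$M_j(x)\le C\lambda_j$.

(i) At a point of $\cU_k$ we have $g_j<1$ for $k_0<j<k$. Such a point is
therefore within $\ell_j$ of $\cC_j$, and \eqref{growth} applies to $x$.

(ii) On $\cC_k$ and on blocks of length at most $\ell_k$ we have just seen that
$M_k\le C\lambda_k$. If $B=(a,b)$ is a longer block, then
\[
\frac1{|B|}\int_B\omega_k(x-y)\,dx\le\frac C{|B|}\,
\omega\Big(\frac{y-a}{|B|}\Big),
\]
as one checks separately for $|y-a|\le2|B|$ and $|y-a|>2|B|$. We integrate
against $\rho(y)\,dy$ and use \eqref{growth} at $a\in\cC_k$.

(iii) If the block $B$ meets $\cU_k$, then \eqref{Phi} and \eqref{growth} with
$j=k-1$ give
\[
\lambda_k|B|=\int_B\rho_k\,dx\le C\lambda_{k-1}(|B|+\ell_{k-1}).
\]
This bounds $|B|$, since $\varepsilon_k$ is small. By \eqref{tele} the
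oscillation of $\chi_{k-1}$ on $B$ is $O(\varepsilon_k)$. On the other blocks
$\chi_{k-1}$ vanishes.

(iv) Let $x\in\cU_k$. By (iii) and the monotonicity of $\Phi_k$ and $Y$, both
$\lambda_k\Phi_k(x)$ and $Y_{k-1}(x)$ lie between $Y(x-2\ell_{k-1})$ and
$Y(x+2\ell_{k-1})$. These two numbers differ by at most
$C\ell_{k-1}M_{k-1}(x)$. Now apply (i).

(v) We have
$\psi_k'-\chi_{k-1}\Phi_k'=\chi_{k-1}'\zeta_k-\chi_{k-1}\rho_{k-1}/\lambda_k$.
This function and $\psi_k$ vanish outside $\cU_k$, and on $\cU_k$ they are
$O(\varepsilon_k)$ by (i), (iv) and \eqref{tele}. Finally
\begin{equation}\label{hk}
G_k*(\chi_{k-1}\Phi_k')=h_k+O(\ell_k/\ell_{k-1})=h_k+O(\varepsilon_k),
\end{equation}
which gives the bound for $\phi_k'-h_k$.
\end{proof}

The constant $\tau_p$ enters through the next lemma.

\begin{Lemma}\label{key}
For $k_0<k\le k_1$ we have, almost everywhere,
\[
|v_k|\,\Pi_k|q_k|\le C\,\Pi_kE_k,\qquad
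-v_k\,\Pi_kq_k\le p\tau_p^2\,\Phi_k'\,\Pi_ke_k+Ck^{-2}\,\Pi_kE_k .
\]
\end{Lemma}

\begin{proof}
Every finite positive measure $\mu$ on $\R$ with finite $p$-th moment satisfies
\begin{equation}\label{ineq}
-\int|\xi|^{p-2}\xi\,d\mu\int\xi\,d\mu\le\tau_p^2\int d\mu\int|\xi|^pd\mu .
\end{equation}
Indeed, unless $\mu$ is concentrated at $0$, we can multiply and dilate it so
that both integrals on the right equal $1$. If $a,b$ are the two integrals on
the left, then \eqref{taup} gives $-4ab\le(a-b)^2\le4\tau_p^2$.

We apply Lemma~\ref{moments} with
\[
R:=\max\big\{N_k^{1/2}/\ell_k,\ (\Pi_kE_k/\lambda_k)^{1/p}\big\}.
\]
Since $R$ is constant on each block, we may apply $\Pi_k$ to the resulting
inequalities. By Lemma~\ref{geom}(ii) we have $\Pi_kQ\le C\lambda_k$, and so
$|v_k|\le CR^{p-1}$.

If $R=N_k^{1/2}/\ell_k$, then \eqref{high} gives
$|v_k|\Pi_k|q_k|\le CN_k^{-(p-1)/2}\Pi_kE_k$, and both claims follow.

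Otherwise $\lambda_kR^p=\Pi_kE_k$, and the first claim follows from
\eqref{rough}. The measure $\mu:=\Pi_k\mu_k$ has mass $\lambda_k\Phi_k'$. Since
$(\ell_kR)^{-\delta}\le Ck^{-2}$, we obtain from \eqref{mJ}--\eqref{me}
\begin{align*}
v_k&=\frac p{\lambda_k}\int|\xi|^{p-2}\xi\,d\mu+O(k^{-2}R^{p-1}),\\
\Pi_kq_k&=m_k(R)^2\int\xi\,d\mu+O(k^{-2}\lambda_kR),\\
\int|\xi|^pd\mu&=\Pi_ke_k+O(k^{-2}\lambda_kR^p).
\end{align*}
By \eqref{rough}, the main terms in the first two lines are $O(R^{p-1})$ and
$O(\lambda_kR)$. We multiply these lines and use \eqref{ineq}, together with
$0\le m_k\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{virial}]
Define the symmetric operators
\[
A_k:=\tfrac12(\phi_kD+D\phi_k),\qquad\widetilde A_k:=m_k(D)A_km_k(D),
\]
and set
\[
\cV:=\sum_{k_0<k\le k_1}\cV_k,\qquad
\cV_k:=\langle\widetilde A_ku,u\rangle=\int\psi_kq_k\,dx .
\]
There are five steps.
\begin{itemize}
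\item[\bf Step 1.] We bound $\cV$ and split $\cV_k'$ into three terms.
\item[\bf Step 2.] We estimate the term due to the motion of the weight.
\item[\bf Step 3.] We estimate the term due to $L$.
\item[\bf Step 4.] We estimate the nonlinear term.
\item[\bf Step 5.] We sum over $k$ and choose $k_0$.
\end{itemize}

\smallskip\noindent{\bf Step 1.}
By Lemma~\ref{geom}(v) and \eqref{rough}, $|\cV|\le C(R\m+R^{1-p}K)$ for every
$R>0$. Hence $|\cV|^p\le C\m^{p-1}K$.

By Lemma~\ref{proj}(c), the maps $t\mapsto\Phi_k,\chi_k,\psi_k$ are Lipschitz
with values in $L^\infty$. For almost every $t\in(0,T)$ all the $\Phi_k$ have
a weak-$*$ derivative. At such a time $g_k=G_k'*\Phi_k$ and $\chi_k$ are
differentiable for every $x$, and $\psi_k$ has a weak-$*$ derivative given by
the product rule. Now
\begin{align*}
\cV_k(s)-\cV_k(t)={}&\int\big(\psi_k(s)-\psi_k(t)\big)q_k(t)\,dx\\
&+\Re\big\langle\widetilde A_k(s)(u(s)+u(t)),u(s)-u(t)\big\rangle .
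\end{align*}
So $\cV_k$ is Lipschitz, and $\cV_k'=I_k+II_k+III_k$ almost everywhere, with
\begin{gather*}
I_k:=\int\partial_t\psi_k\,q_k\,dx,\qquad
II_k:=2\Re\langle\widetilde A_ku,-iLu\rangle,\\
III_k:=2\Re\langle\widetilde A_ku,i|u|^{2\sigma}u\rangle .
\end{gather*}

\smallskip\noindent{\bf Step 2.}
We claim that
\begin{equation}\label{I}
I_k\le p\tau_p^2\int h_k|F|^2dx+Ck^{-2}K .
\end{equation}
By \eqref{cont} and \eqref{Phi},
\[
\partial_t\psi_k=-\chi_{k-1}v_k+W_k,\qquad
W_k:=\chi_{k-1}\frac{J_{k-1}}{\lambda_k}+\zeta_k\,\partial_t\chi_{k-1}.
\]
The functions $v_k$, $\Phi_k'$ and $\Pi_k\chi_{k-1}$ are constant on each
$k$-block, and $\int\Pi_kE_k\,dx\le CK$. Hence Lemma~\ref{geom}(iii),
Lemma~\ref{key} and \eqref{hk} give
\begin{align*}
-\int\chi_{k-1}v_kq_k\,dx
&\le-\int(\Pi_k\chi_{k-1})\,v_k\,\Pi_kq_k\,dx+C\varepsilon_kK\\
&\le p\tau_p^2\int(\Pi_k\chi_{k-1})\,\Phi_k'\,e_k\,dx+Ck^{-2}K\\
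&\le p\tau_p^2\int h_k|F|^2dx+Ck^{-2}K .
\end{align*}

We turn to $W_k$. It vanishes outside $\cU_k$, because the nonnegative
function $\chi_{k-1}$ has zero derivative at its zeros. Let $\Pi_{k_0}$ be the
identity, and for $k_0\le j<k$ set
\[
X_j:=\omega_j*\big(|F|^2+\Pi_jE_j\big),\qquad\text{so that }\int X_j\,dx\le CK .
\]
For $j>k_0$, use \eqref{rough} with
$R=\max\{1/\ell_j,(\Pi_jE_j/\lambda_j)^{1/p}\}$ and Lemma~\ref{geom}(ii) to get
$|v_j|\le CR^{p-1}$. Since $\partial_tg_j=-G_j'*v_j$, Jensen's inequality
yields
\[
\ell_j|\partial_tg_j|\le C\big(\ell_j^{1-p}+(X_j/\lambda_j)^{1-1/p}\big).
\]
On $\cU_k$ the same bound holds for $|J_j|/\lambda_j$, $k_0\le j<k$, by
\eqref{rough} and Lemma~\ref{geom}(i). There we also have
$|\zeta_k|/\ell_j\le C\lambda_j/\lambda_k$, by Lemma~\ref{geom}(iv) and
\eqref{ratio}. As $|\partial_t\chi_{k-1}|\le\sum_{k_0<j<k}|\partial_tg_j|$, we
conclude that
\[
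|W_k|\le C\sum_{j=k_0}^{k-1}\Big(\frac{\lambda_j}{\lambda_k}\Big)^{1/p}
\Big(\ell_k^{1-p}+\Big(\frac{X_j}{\lambda_k}\Big)^{1-1/p}\Big).
\]
Next, \eqref{high} and the last inequality in \eqref{rough}, with
$R=(X_j/\lambda_k)^{1/p}$, give
\[
\Big(\ell_k^{1-p}+\Big(\frac{X_j}{\lambda_k}\Big)^{1-1/p}\Big)|q_k|
\le C\Big(E_k+\frac{X_jM_k}{\lambda_k}\Big).
\]
By Lemma~\ref{geom}(iii), $X_j$ varies by a bounded factor on every $k$-block
which meets $\cU_k$. Thus Lemma~\ref{geom}(ii) implies
$\int_{\cU_k}X_jM_k\,dx\le C\lambda_kK$. It follows that
$\int|W_kq_k|\,dx\le C\varepsilon_k^{1/p}K$, and \eqref{I} is proved.

\smallskip\noindent{\bf Step 3.}
We claim that
\begin{equation}\label{II}
II_k\le p\int h_k|F|^2dx+Ck^{-2}(K+\m).
\end{equation}
The contribution of $|D|^p$ is $\langle i[|D|^p,A_k]w_k,w_k\rangle$. In the
variable $x/\ell_k$ the operator $A_k$ becomes $A=\frac12(\phi D+D\phi)$ with
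$\phi:=\ell_k^{-1}\phi_k(\ell_k\,\cdot)$. By Lemma~\ref{geom}(v), $\phi'$ stays
in a bounded subset of $\mathcal B^\infty$. The spectrum of $w_k$ now lies in
$\{|\xi|\ge N_k\}$, so we may replace $|\xi|^p$ and $|\xi|^{p/2}$ by the smooth
symbols
\begin{equation}\label{aL}
a(\xi):=(1-\theta(\xi))|\xi|^p,\qquad\Lambda(\xi):=(1-\theta(\xi))|\xi|^{p/2}.
\end{equation}
By Lemma~\ref{calc}(b), the operator
$i[a(D),A]-p\Lambda(D)\phi'\Lambda(D)$ has order $p-1$, with uniform bounds.
On $w_k$ the gain of one derivative gives a factor $N_k^{-1}$. Back in the
variable $x$, this means that
\[
\langle i[|D|^p,A_k]w_k,w_k\rangle=p\int\phi_k'\,|m_k(D)F|^2dx+O(N_k^{-1}K).
\]
Replacing $\phi_k'$ by $h_k$ costs $O(\varepsilon_kK)$.

Let $\kappa_k$ be the convolution kernel of $1-m_k(D)$. The symbols
$1-m_k(N_k\xi/\ell_k)$ are bounded in $S^0$, so their kernels are
$O(|z|^{-1}\langle z\rangle^{-2})$. Hence
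$\int|\kappa_k(z)||z|^{1/2}dz\le C(\ell_k/N_k)^{1/2}$. By \eqref{tele} we have
$|h_k^{1/2}(x)-h_k^{1/2}(y)|\le C(|x-y|/\ell_k)^{1/2}$. Schur's test shows that
$[h_k^{1/2},m_k(D)]$ has norm $O(N_k^{-1/2})$ on $L^2$. Since $0\le m_k\le1$,
\[
\|h_k^{1/2}m_k(D)F\|\le\|h_k^{1/2}F\|+CN_k^{-1/2}\|F\|.
\]
This proves \eqref{II} when $L_1=0$.

All derivatives of $\phi_k(\ell_k\,\cdot)$ are
$O(\|\psi_k\|_{L^\infty})=O(\varepsilon_k)$. The same change of variable
therefore gives
$\||D|^{p/2-1}\widetilde A_ku\|\le C\varepsilon_k\|F\|$. Here we use that
homogeneous and inhomogeneous Sobolev norms are equivalent on the range of
$m_k(D)$, in both variables. Consequently
\[
|\langle\widetilde A_ku,L_1u\rangle|\le\|\widetilde A_ku\|_{H^{p/2-1}}
\|L_1u\|_{H^{1-p/2}}\le C\varepsilon_k(K+\m),
\]
and \eqref{II} follows.

\smallskip\noindent{\bf Step 4.}
Put $r_k:=(A_k-\widetilde A_k)u$. An integration by parts gives
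\[
2\Re\langle A_ku,i|u|^{2\sigma}u\rangle
=-\frac\sigma{\sigma+1}\int\phi_k'|u|^{2\sigma+2}dx .
\]
By Lemma~\ref{geom}(v) and H\"older's inequality, then,
\begin{equation}\label{IIIa}
III_k\le-\frac\sigma{\sigma+1}\int h_k|u|^{2\sigma+2}dx+C\varepsilon_kU
+2\|r_k\|_{L^{2\sigma+2}}\,U^{\frac{2\sigma+1}{2\sigma+2}} .
\end{equation}
To estimate $r_k$ we write
\begin{equation}\label{rk}
r_k=A_k(\kappa_k*u)+(D\kappa_k)*(\phi_kw_k)+\tfrac i2\,\kappa_k*(\phi_k'w_k).
\end{equation}
For $k\le2k_0$, Young's inequality bounds $\|r_k\|_{L^{2\sigma+2}}$ by a
constant depending on $k_0$ and $\m$.

Let $k>2k_0$ and define
\[
\cU_k':=\{x:\dist(x,\cU_k)\le2\ell_{k-1}\},\qquad
\cZ_k:=\big\{x\in\cU_k':\max\{M_{k-1},\rho\}>\lambda_k^{1/2}\big\}.
\]
We first show that $\cZ_k$ is small. The integer $j:=\lceil k/2\rceil$ satisfies
$k_0<j<k$ and $\lambda_k^{1/8}\le\lambda_j\le\lambda_k^{1/4}$. Split
$u=u^\flat+u^\sharp$ with $u^\flat:=\theta(\ell_jD)u$. Then
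$|u^\flat|^2\le CM_j$, and so $\omega_{k-1}*|u^\flat|^2\le CM_j$. On $\cU_k'$ we
have $M_j\le C\lambda_k^{1/4}$ by Lemma~\ref{geom}(i). If $k_0$ is large, it
follows that $|u^\sharp|^2+\omega_{k-1}*|u^\sharp|^2\ge1$ on $\cZ_k$. Hence
\begin{equation}\label{Z}
|\cZ_k|\le C\|u^\sharp\|^2\le C\ell_j^pK\le C\lambda_k^{-\beta/8}K .
\end{equation}
Set $b_k:=\omega_{k-1}*|u|$. On $\cU_k'$ we have
$b_k^2\le CM_{k-1}\le C\lambda_k$. By \eqref{Z} and the choice of $\beta$,
\begin{equation}\label{Zint}
\int_{\cZ_k}b_k^{2\sigma+2}dx
+\int_{\cZ_k\cap\{\rho\le\lambda_k\}}|u|^{2\sigma+2}dx
\le C\lambda_k^{-\sigma-1}K .
\end{equation}

The symbol $1-m_k(\xi/\ell_k)$ is supported in $\{|\xi|\le N_k^2\}$ and has
uniformly bounded derivatives. Also $\ell_{k-1}/\ell_k\le e^{3\beta k^2}$. Thus
\[
|\kappa_k|+\ell_{k-1}|D\kappa_k|\le e^{Ck^2}\omega_{k-1}.
\]
The function $\phi_k$ is supported within distance $\ell_k$ of $\cU_k$, and
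Lemma~\ref{geom}(iv) gives
\[
\ell_{k-1}^{-1}|\phi_k|+|\phi_k'|\le e^{Ck^2}M_{k-1}/\lambda_k .
\]
Let $f_k$ equal $M_{k-1}b_k/\lambda_k$ on $\cU_k'$ and $0$ elsewhere. The first
term of \eqref{rk} is then at most $e^{Ck^2}f_k$ in modulus. For the other two
we use $|w_k|\le|u|+e^{Ck^2}b_k$ and partition $\R$ into intervals of length
$\ell_{k-1}$. Those which meet the support of $\phi_k$ lie in $\cU_k'$. On each
of them $\omega_{k-1}(x-\cdot)$, $M_{k-1}$ and $b_k$ vary by a bounded factor,
and the mean of $|u|$ is at most $Cb_k$. We obtain
\[
|r_k|\le e^{Ck^2}\big(f_k+\omega_{k-1}*f_k\big).
\]
Now $f_k\le\lambda_k^{-1/2}b_k$ outside $\cZ_k$, and $f_k\le Cb_k$ on $\cZ_k$.
By Young's inequality and \eqref{Zint},
\[
\|r_k\|_{L^{2\sigma+2}}\le e^{Ck^2}\lambda_k^{-1/2}(U+K)^{\frac1{2\sigma+2}}
\le Ck^{-2}(U+K)^{\frac1{2\sigma+2}} .
\]
Inserting the bounds for $r_k$ in \eqref{IIIa}, we get
\begin{equation}\label{III}
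III_k\le-\frac\sigma{\sigma+1}\int h_k|u|^{2\sigma+2}dx+Ck^{-2}(K+U)+c_k,
\end{equation}
where $c_k=0$ for $k>2k_0$, and the remaining $c_k$ depend only on
$k_0,\m,p,\sigma,L_1$.

\smallskip\noindent{\bf Step 5.}
The set $\{\chi_{k_1}>0\}$ is contained in every $\cU_k$. For
$2k_0<k\le k_1$, its points with $\lambda_{k-1}<\rho\le\lambda_k$ belong to
$\cZ_k$. Since $\rho\le\lambda_{k_1}$, inequality \eqref{Zint} gives
\[
\int\chi_{k_1}|u|^{2\sigma+2}dx\le\lambda_{2k_0}^\sigma\m
+C\sum_{k>2k_0}\lambda_k^{-\sigma-1}K .
\]
We add \eqref{I}, \eqref{II} and \eqref{III}, sum over $k$, and use
\eqref{tele}. The result is
\[
\cV'\le p(1+\tau_p^2)K-\frac\sigma{\sigma+1}U+\frac C{k_0}(K+U)+C_1,
\]
where $C_1$ depends only on $k_0,\m,p,\sigma,L_1$. It remains to take
$k_0\ge C/\epsilon$.
\end{proof}

\section{The semilinear problem}\label{secsemi}

We first recall the standard local theory.

\begin{Lemma}\label{local}
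Let $\sigma>p>1$. Every $u_0\in H^{p/2}$ generates a unique maximal solution
$u\in C([0,T^*);H^{p/2})$, which conserves mass and energy. The time $T^*$ is a
lower semicontinuous function of $u_0$. If $T^*<\infty$, then
$\|u(t)\|_{H^{p/2}}\to\infty$ as $t\to T^*$. If $u_0\in H^p$, then
$u\in C([0,T^*);H^p)\cap C^1([0,T^*);L^2)$. If $\sigma$ is an integer and
$u_0\in H^\infty$, then $u\in C([0,T^*);H^\infty)$.
\end{Lemma}

\begin{proof}
By the Kato--Rellich theorem, $L$ is self-adjoint on $H^p$ and bounded below.
Its form domain is $H^{p/2}$ and the domain of $L^j$ is $H^{jp}$. So $e^{-itL}$
is a bounded strongly continuous group on these spaces.

The function $z\mapsto|z|^{2\sigma}z$ is of class $C^{\lceil p\rceil+1}$, since
$2\sigma>p+1$, and $H^{p/2}\subset L^\infty$. By Moser's estimates
(see \cite[Ch.~5]{RS}), for $s=p/2$ and $s=p$ the nonlinearity is Lipschitz on
bounded subsets of $H^s$, and its $H^s$ norm is at most
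$C(\|u\|_{L^\infty})\|u\|_{H^s}$. The same holds for all $s\ge p/2$ if $\sigma$
is an integer.

Picard iteration now gives existence, uniqueness, continuous dependence and
the behaviour at $T^*$. Gronwall's inequality gives the persistence of
regularity. The conservation laws follow by differentiation if $u_0\in H^p$,
and by approximation in general.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) By frequency truncation and the lower semicontinuity of $T^*$, we may
assume that $u_0\in H^p$. Write $\cE:=\cE(u_0)<0$. Since $L_1$ has order at
most $p-1$, conservation of mass and energy gives, for every $\epsilon>0$,
\begin{equation}\label{UK}
\frac U{\sigma+1}=\langle Lu,u\rangle-\cE\ge(1-\epsilon)K-C_\epsilon\m+|\cE| .
\end{equation}
As $\sigma>\sigma_p>1$, we can fix $\epsilon\in(0,1)$ so that
\[
\big(\sigma-(\sigma+1)\epsilon\big)(1-\epsilon)\ge\sigma_p+2\epsilon .
\]
Let $T<T^*$ and let $\cV$ be given by Theorem~\ref{virial}. From \eqref{vir} and
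\eqref{UK} we get $\cV'\le-\epsilon K-|\cE|+C_2$, with $C_2>0$ depending only on
$\m,p,\sigma,L_1$. Take $\cE_0:=2C_2$. Then, almost everywhere in $[0,T]$,
\[
\cV'\le-\frac\epsilon{C_1}|\cV|^p-\frac{|\cE|}2 .
\]
We separate the variables and use $p>1$:
\[
T\le\int_{\R}\frac{dy}{\epsilon C_1^{-1}|y|^p+|\cE|/2}=C_0|\cE|^{-1+1/p}.
\]
Letting $T\to T^*$ we obtain \eqref{life}.

(ii) If $L_1=0$ and $\nu>0$, then $\nu^{p/(2\sigma)}u(\nu^pt,\nu x)$ is again a
solution. Its mass is $\nu^{p/\sigma-1}\|u_0\|^2$ and its energy is
$\nu^{p/\sigma+p-1}\cE(u_0)$. For large $\nu$ it satisfies the assumptions of
(i) with $\m=1$. Hence $T^*<\infty$.

In both cases $K\to\infty$ as $t\to T^*$, by Lemma~\ref{local}. Since
$U\le\|u\|_{L^\infty}^{2\sigma}\|u_0\|^2$, inequality \eqref{UK} shows that
$\|u\|_{L^\infty}\to\infty$ as well.
\end{proof}

\section{Further generalizations}\label{secgen}

The estimates of Section~\ref{secvir} are local in $x$ and use no dispersive
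decay. They therefore apply to periodic solutions.

\begin{Th}\label{circle}
Theorem \ref{main}\,{\rm(i)} holds on $\R/2\pi\mathbb Z$, for smooth periodic
coefficients $a_j$.
\end{Th}

\begin{proof}
We view $u$ as a periodic function on $\R$, and take the mass, $K$, $U$, $\cV$
and all unweighted norms over one period. The proof of Lemma~\ref{moments}
involves only norms with the integrable weight $\omega$. So $J_k$ is well
defined and the lemma still holds.

Let $Y:=\int_0^x\rho\,dy+c(t)$, where $c$ is chosen so that
$\partial_tY_{k_0}(t,0)=-J_{k_0}(t,0)$. Then
$Y_k(x)-Y_{k_0}(0)=\int(\Gamma_{k_0,0}-\Gamma_{k,x})\rho\,dy$, with a compactly
supported test function, and differentiation gives \eqref{cont}.
Lemma~\ref{proj} applies to $Y_k/\lambda_k$, because $\m\le\lambda_k$. In its
notation, $\Omega(x+2\pi)-\Omega(x)$ is affine. Hence the blocks and the
functions $\zeta_k,\chi_k,\psi_k$ are periodic.

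The Sobolev bounds used in Step 3 hold uniformly on circles of length at least
$1$. To see this, square the weighted bounds of Lemma~\ref{calc}(a) and
integrate the centre of the weight over a period. The remaining arguments of
Section~\ref{secvir} and the proof of Theorem~\ref{main}(i) are unchanged.
\end{proof}

In several variables we can apply the construction to the marginals of
$|u|^2$. For a range of powers, this gives a result of the type of
\cite{BL,BHL} without radial symmetry.

\begin{Th}\label{Rn}
Let $n\ge2$, $p>1$, $s\ge p$, $s>n/2$ and
\[
p\Big(\frac1n+\tau_p^2\Big)<\sigma<\frac p{n-1}.
\]
Then the equation $D_tu+|D_x|^pu=|u|^{2\sigma}u$ has no solution
$u\in C([0,\infty);H^s(\R^n))$ with negative energy.
\end{Th}

For $n=2$ this includes the biharmonic equation with $5/2<\sigma<4$ and, by
Remark~\ref{values}, the cubic equation with $4/3<p<2$.

\begin{proof}
Such a solution is $C^1$ with values in $L^2$ and conserves mass and energy.
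Write $x=(x_1,x')$ and $\vartheta:=(n-1)\sigma/p<1$. We repeat
Section~\ref{secvir} in the variable $x_1$, with
$\beta:=16(\sigma+1)/(1-\vartheta)$. The densities $|u|^2$, $|F|^2$ and
$\Re(\bar w_kD_1w_k)$ are integrated in $x'$, the multipliers are $m_k(|\xi|)$,
and $A_k:=\frac12(\phi_kD_1+D_1\phi_k)$.

Lemma~\ref{moments} holds for the measures $\mu_k$ on $\R^n$, with the moments
$\int|\xi|^{p-2}\xi_1d\mu_k$ and $\int\xi_1d\mu_k$. In its proof the weights
depend on $x_1$ alone. The kernel of $\theta(|D|)|D|^r$ is
$O(\langle z\rangle^{-n-r})$, so its $L^1_{z'}$ norm is
$O(\langle z_1\rangle^{-1-r})$, as required there. Lemma~\ref{geom} concerns only
the marginal $\rho$. Inequality \eqref{ineq} holds for the new moments because
$|\xi_1|\le|\xi|$. Thus Lemma~\ref{key} and Steps 1 and 2 are unchanged.

In Step 3 we have $\xi_1\partial_{\xi_1}|\xi|^p=p\xi_1^2|\xi|^{p-2}$. So
\eqref{II} holds with $F_1:=D_1|D|^{-1}F$ in place of $F$ in the integral.

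In Step 4 we prove \eqref{Z} with $u^\flat:=\theta(\ell_jD_1)u$, taking
$L^2_{x'}$ norms. In the estimate of $r_k$ we take $L^1_{x'}$ norms of the
kernels and $L^{2\sigma+2}_{x'}$ norms of the functions. Thus $|u|$ is replaced
by $y(x_1):=\|u(x_1,\cdot)\|_{L^{2\sigma+2}}$, and $b_k=\omega_{k-1}*y$. Let
$f(x_1):=\||D_{x'}|^{p/2}u(x_1,\cdot)\|^2$, so that $\int f\,dx_1\le K$. The
Gagliardo--Nirenberg inequality in $\R^{n-1}$ and H\"older's inequality give
\[
y^{2\sigma+2}\le C\rho^{\sigma+1-\vartheta}f^\vartheta,\qquad
b_k^{2\sigma+2}\le CM_{k-1}^{\sigma+1-\vartheta}(\omega_{k-1}*f)^\vartheta .
\]
Hence the left side of \eqref{Zint} is at most
$C\lambda_k^{\sigma+1}|\cZ_k|^{1-\vartheta}K^\vartheta\le
C\lambda_k^{-\sigma-1}K$, and Step 4 goes through. In Step 5 the set
$\{\rho\le\lambda_{2k_0}\}$ contributes at most
$C\lambda_{2k_0}^\sigma\m^{1-\vartheta}K^\vartheta$, which is bounded by $K/k_0$
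plus a constant.

We do this in each of the $n$ directions and add. As $\sum_i\|F_i\|^2=K$, we
obtain a function $\cV$ with $|\cV|^p\le C_1K$ and
\[
\cV'\le p(1+n\tau_p^2)K-\frac{n\sigma}{\sigma+1}U+\epsilon(K+U)+C_1 .
\]
By assumption $n\sigma>p(1+n\tau_p^2)$. Scaling multiplies the mass by
$\nu^{p/\sigma-n}$ and the energy by $\nu^{p/\sigma+p-n}$, where the first
exponent is negative and the second is positive. The proof of
Theorem~\ref{main} now bounds the length of any interval on which a solution
with negative energy exists.
\end{proof}

\begin{Rem}\label{gap}
We do not know whether Theorem~\ref{main} holds for $p<\sigma\le\sigma_p$. The
following formal computation shows the difficulty. For $L_1=0$, a localized
travelling wave $e^{ibt}W(x-ct)$ satisfies
\[
\sigma\cE(W)=(\sigma-p)\||D|^{p/2}W\|^2+c\langle DW,W\rangle,\qquad
c\|W\|^2=p\langle|D|^{p-2}DW,W\rangle .
\]
When $p\ne2$ these identities allow the velocity and the momentum to have
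opposite signs. Inequality \eqref{ineq} then forces $\cE(W)\ge0$ only if
$\sigma\ge\sigma_p$. An extension to all $\sigma>p$ would have to exclude
travelling waves of negative energy by other means.
\end{Rem}

\appendix

\section{The projection with constrained slope}\label{appA}

Let $Z\in C^1(\R)$ be nondecreasing and satisfy
\begin{equation}\label{Zhyp}
Z(y)-Z(x)\le1+\tfrac12(y-x)\qquad\text{for }x<y .
\end{equation}
Set $\Omega(x):=\int_0^x(y-Z(y))\,dy$ and let $\Omega^c$ be its convex envelope.
Put $\varpi:=\Omega-\Omega^c\ge0$ and $\cC:=\{\varpi=0\}$. The components of
$\R\setminus\cC$ are called blocks, and $\Pi$ denotes the operator which takes
the mean on each block and is the identity on $\cC$.

\begin{Lemma}\label{proj}
The blocks have length at most $2$, and $\Omega^c\in C^1$. The function
$\Phi:=x-(\Omega^c)'=Z+\varpi'$ is Lipschitz, and the following hold.
\begin{itemize}
\item[(a)] $\Phi=Z$ on $\cC$, $\Phi'=1$ on the blocks, and
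$\Phi'=\Pi Z'\in[0,1]$ almost everywhere.
\item[(b)] $\int_{|y-x|\le d}Z'\,dy\le4d$ for all $x\in\cC$ and $d>0$.
\item[(c)] Suppose that $Z$ depends on $t\in[0,T]$ and that $\partial_tZ$ is
continuous and bounded. Then $t\mapsto\Phi$ is Lipschitz for the $L^\infty$
norm. For almost every $t$ its difference quotients converge weak-$*$ to
$\Pi\,\partial_tZ$.
\end{itemize}
\end{Lemma}

\begin{proof}
By \eqref{Zhyp}, $\Omega$ and $\Omega^c$ grow quadratically. Since $\Omega^c$ is
affine on each block, the blocks are bounded. At a point of $\cC$, a supporting
line of $\Omega^c$ supports $\Omega$ and is therefore its tangent. Hence
$\Omega^c\in C^1$, and on $\cC$ we have $\Phi=Z$ and $1-Z'=\Omega''\ge0$. On a
block $(a,b)$ we have $\Phi'=1$. Thus $b-a=Z(b)-Z(a)$, and $b-a\le2$ by
\eqref{Zhyp}. It follows that $\Phi$ is a primitive of $\Pi Z'$, which proves (a).

For $x\in\cC$ the inequality $\Omega(x+2d)+\Omega(x-2d)\ge2\Omega(x)$ reads
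\[
\int(2d-|y-x|)_+\,Z'(y)\,dy\le4d^2 ,
\]
and this implies (b).

For (c) we use the formula
\[
(\Omega^c)'(x)=\sup_{a<x}\ \inf_{b>x}\ \frac{\Omega(b)-\Omega(a)}{b-a}.
\]
To check it, subtract the tangent of $\Omega^c$ at $x$. Then $\Omega$ is
nonnegative, of class $C^1$, and vanishes at some points $a_0\le x\le b_0$.
Letting $b\downarrow b_0$ shows that the right side is at most $0$, and letting
$a\uparrow a_0$ shows that it is at least $0$. The formula implies that the map
$Z\mapsto\Phi$ does not increase $L^\infty$ distances. So $\Phi$ and $\varpi'$
are Lipschitz in $t$, uniformly in $x$.

The same is true of $\varpi$. Indeed, given $t$ and $x$, choose $x_0\in\cC(t)$
with $|x-x_0|\le1$. Since $\varpi(s,x_0)\ge0=\varpi(t,x_0)$, integration of
$\varpi'$ gives $\varpi(s,x)-\varpi(t,x)\ge-2\|\partial_tZ\|_{L^\infty}|s-t|$.
We then exchange $s$ and $t$.

For almost every $t\in(0,T)$, the derivative $\partial_t\varpi(t,x)$ exists at
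all rational $x$. Fix such a $t$. The difference quotients of $\varpi$ are
equi-Lipschitz in $x$, so they converge locally uniformly to a Lipschitz
function $\dot\varpi$. It vanishes on $\cC$ because $\varpi\ge0$, and therefore
$\dot\varpi'=0$ almost everywhere on $\cC$. The difference quotients of $\Phi$
converge weak-$*$ to $\partial_tZ+\dot\varpi'$.

A compact subinterval of a block remains inside a block at nearby times, and
there $\Phi'=1$. So the limit is constant on each block. Since $\dot\varpi$
vanishes at both endpoints, this constant is the mean of $\partial_tZ$.
\end{proof}

\section{Pseudo-differential estimates}\label{appB}

Let $S^r$ be the usual class of symbols with
$|\partial_x^j\partial_\xi^lb|\le C_{j,l}\langle\xi\rangle^{r-l}$. We call an
operator \emph{localized of order $r$} if its symbol $b$ satisfies
$\langle x\rangle^\nu b\in S^r$ for every $\nu$. This property is preserved by
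composition with operators with symbols in $S^{r'}$, the orders being added.
Set $\|u\|_{(s)}:=\|\omega^{1/2}u\|_{H^s}$. The following facts belong to the
standard calculus; see \cite[Ch.~2--3]{KG} and \cite[\S\S18.5--18.6]{H}. All
bounds depend on finitely many seminorms.

\begin{Lemma}\label{calc}
\begin{itemize}
\item[(a)] If $b\in S^r$, then $b(x,D)$ is bounded from $H^s$ to $H^{s-r}$, and
$\|b(x,D)u\|_{(s-r)}\le C\|u\|_{(s)}$. If $B$ is localized of order $r$, then
$\|Bu\|\le C\|u\|_{(r)}$ and $|\langle Bu,u\rangle|\le C\|u\|_{(r/2)}^2$.
\item[(b)] If $b=b(\xi)\in S^r$ and $\phi\in\mathcal B^\infty$, then
$i[b(D),\phi]-\phi'b'(D)$ has its symbol in $S^{r-2}$, with bounds depending only
on those of $b$ and $\phi'$. If $\phi'$ has compact support, this operator is
localized of order $r-2$.
\end{itemize}
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{moments}]
The inequalities are invariant under the change of variable
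$y\mapsto x+\ell_ky$. The coefficients of $L_1$ become
$\ell_k^{p-j}a_j(x+\ell_ky)$ and stay in a bounded subset of
$\mathcal B^\infty$. So we assume $x=0$ and $\ell_k=1$, and drop the index $k$.
Then $m$ stays in a bounded subset of $S^0$, $M=\|u\|_{(0)}^2$ and
$E=\|F\|_{(0)}^2$.

From $u=\theta(D)u+(1-\theta(D))|D|^{-p/2}F$ we get
$\|u\|_{(p/2)}^2\le C(M+E)$. Since
$\langle\xi\rangle^s\le R^s+R^{s-p}\langle\xi\rangle^p$ and $R\ge1$,
\begin{equation}\label{interp}
\|u\|_{(s/2)}^2\le CR^sQ\qquad(0\le s\le p).
\end{equation}
We also have $(\int\omega|u|\,dy)^2\le CM$. Recall that for $r>0$ the kernel of
$\theta(D)|D|^r$ is $O(\langle z\rangle^{-1-r})$. Let $a$ and $\Lambda$ be as in
\eqref{aL}.

To prove \eqref{mJ}, write $L=a(D)+L_1+\theta(D)|D|^p$. The operators
$i[a(D),\Gamma]-\gamma a'(D)\gamma$ and $[L_1,\Gamma]$ are localized of order
$p-2$, and $a'(\xi)-p|\xi|^{p-2}\xi$ is bounded. If $\Gamma(y)\ne\Gamma(z)$, then
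$|y|,|z|\le1+|y-z|$. Hence the kernel of $[\theta(D)|D|^p,\Gamma]$ is
$O(\omega(y)\omega(z))$. Altogether, the left side of \eqref{mJ} is at most
\[
C\big(M+\|u\|_{(p/2-1)}^2\big)\le CR^{(p-2)_+}Q=CR^{p-1-\delta}Q .
\]

Next,
\[
|D|^{p/2}(\gamma u)-\gamma F=[\Lambda(D),\gamma]u+\theta(D)|D|^{p/2}(\gamma u)
-\gamma\,\theta(D)|D|^{p/2}u .
\]
The commutator is localized of order $p/2-1$, and the last two terms have norm
$O(M^{1/2})$. So the left side has squared norm at most $CR^{(p-2)_+}Q$. Also
$e=\|\gamma F\|^2\le CR^pQ$. This gives \eqref{me}, because
$\frac12(p+(p-2)_+)\le p-\delta$. The first inequality in \eqref{rough} follows.

We have $q=\langle D(\gamma w),\gamma w\rangle$ with $w=m(D)u$. Since
$[m(D),\gamma]$ is localized of order $-1$,
\[
q=\int\xi\,m(\xi)^2d\mu+O(M).
\]
By the definition of $m$,
\[
|\xi|\,|m(\xi)^2-m(R)^2|\le Ck^{-2}|\xi|\,\big|\log|\xi/R|\big|
\le Ck^{-2}R\big(1+|\xi/R|^p\big),
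\]
and we obtain \eqref{mq}.

The symbols $N^{(p-1)/2}m(\xi)|\xi|^{-p/2}$ are bounded in $S^{-1/2}$. Therefore
$|q|\le C\|w\|_{(1/2)}^2\le CN^{1-p}E$, which is \eqref{high}.

Finally, the bounds for $J$ and $q$ in \eqref{rough} follow from \eqref{mJ},
\eqref{mq} and the first inequality in \eqref{rough}. For $0<R<1$ the bound for
$q$ follows from \eqref{high}.
\end{proof}

\end{document}
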